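\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Av}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cN}{\mathcal{N}}

\title[The exponent $1/2$ at every length]{The exponent $1/2$ at every length:
block complexity of algebraic numbers in an integer base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Write $p(n,\xi,b)$ for the number of different strings of $n$ consecutive base-$b$ digits of a
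real algebraic irrational $\xi$. Bugeaud and Evertse ($\eta<1/11$) and Stephan ($\eta<1/4$, then
$\eta<1/2$) showed that $p(n,\xi,b)>n(\log n)^\eta$ for infinitely many $n$. We prove that
$p(n,\xi,b)\ge c\,n\sqrt{\log n}/\log\log n$ for \emph{every} $n\ge3$, with an effectively
computable $c>0$. The upper limits in the earlier theorems are therefore limits. The proof does
not use the Subspace Theorem. Low complexity at a single length places the blocks of digits on an
algebraic curve of small height, and a rank bound for sparse matrices excludes this curve.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Digits of algebraic numbers}
Fix an integer $b\ge2$ and a real algebraic irrational number
$\xi=\lfloor\xi\rfloor+\sum_{j\ge1}a_jb^{-j}$, with digits $a_j\in\{0,\dots,b-1\}$. Put
\[
  p(n)=p(n,\xi,b)=\#\{a_{t+1}\cdots a_{t+n}:t\ge0\}.
\]
A conjecture going back to Borel \cite{Bor50} predicts $p(n)=b^n$. The literature contains the
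following bounds.
\begin{itemize}
\item Ferenczi and Mauduit \cite{FM97} obtained $p(n)-n\to\infty$.
\item Adamczewski and Bugeaud \cite{AB07}, building on their work with Luca \cite{ABL04}, obtained
  $p(n)/n\to\infty$, without a rate. Bugeaud \cite{Bug08} gave an explicit linear lower bound.
\item Bugeaud and Evertse \cite{BE08} established
  \begin{equation}\label{eq:limsup}
    \limsup_{n\to\infty}\frac{p(n)}{n(\log n)^\eta}=+\infty
  \end{equation}
  for $\eta<1/11$.
\item Stephan extended \eqref{eq:limsup} to $\eta<1/4$ in \cite{Ste26a} and to $\eta<1/2$ in
  \cite{Ste26b}. Both papers also treat continued fractions and the steering word of $(3/2)^n$.
\end{itemize}

\subsection*{Infinitely many lengths and all lengths}
The proofs of \eqref{eq:limsup} assume that $p(n)$ is small at many widely separated lengths. Each
length supplies an approximation to $\xi$, and the quantitative Subspace Theorem limits the number
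of approximations. A single length at which $p(n)$ is small is not excluded in this way. The
distinction matters, since the complexity of a word can be linear along one sequence of lengths
and superpolynomial along another \cite{Fer96}. We know of no published bound that gains a power
of $\log n$ for all large $n$.

\subsection*{Results}

\begin{theorem}\label{thm:main}
Let $b\ge2$ be an integer and let $\xi$ be real, algebraic and irrational. There is an effectively
computable $c=c(\xi,b)>0$ such that
\[
  p(n,\xi,b)\ge c\,\frac{n\sqrt{\log n}}{\log\log n}\qquad\text{for every }n\ge3.
\]
In particular, $\displaystyle\lim_{n\to\infty}\frac{p(n,\xi,b)}{n(\log n)^\eta}=+\infty$ for
every $\eta<1/2$.
\end{theorem}

This contains \cite[Thm.~1.1]{Ste26a} and \cite[Thm.~A]{Ste26b}. As a transcendence criterion, it
says that an irrational number is transcendental once $p(n)=O(n(\log n)^\eta)$ holds along
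\emph{some} infinite sequence of lengths, for some $\eta<1/2$.

We may take $0<\xi<1$. Let $f\in\Z[X]$ be the minimal polynomial of $\xi$, and $d\ge2$ its degree.
For large $n$ put
\[
  k=\Bigl\lfloor c_0\frac{\sqrt{\log n}}{\log\log n}\Bigr\rfloor,\qquad T_0=k^{d+3},\qquad
  T=k^{C_0k}.
\]
We choose a large integer $C_0$, then a large integer $A$, then a small $c_0>0$. Implied constants
depend only on $\xi$ and $b$, and $n$ is large in terms of all these data. Every constant is
effective. Note that $T=n^{o(1)}$ and $\log n\le k^3$.

\begin{proposition}\label{prop:main}
No sufficiently large $n$ satisfies both inequalities
\begin{equation}\label{eq:H}
  p(3n)\le kn,\qquad p(n+1)-p(n)\le k.
\end{equation}
\end{proposition}

\begin{proof}[Deduction of Theorem~\ref{thm:main}]
Let $N$ be large, and let $k_1$ be the value of $k$ at $\lceil N/6\rceil$. Suppose that
$p(N)\le k_1N/7$. Every $n\in[N/6,N/3]$ then satisfies the first inequality of \eqref{eq:H}, so
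$p(n+1)-p(n)>k_1$. Summing gives $p(N)\ge k_1(N/6-1)$, a contradiction. Decreasing $c$ covers the
remaining lengths.
\end{proof}

\subsection*{The method}
Under \eqref{eq:H} the expansion consists of $O(k)$ fixed words, interrupted by periodic runs of
arbitrary lengths (Section~\ref{sec:word}). There are three further steps.
\begin{itemize}
\item Because $\xi$ is algebraic, the first $T_0n$ digits involve only $O(k\log k)$ independent
  lengths. Hence the words begin close to multiples of one large integer $M$
  (Section~\ref{sec:lengths}).
\item We replace $b^M$ by a variable $Z$. After a change of coordinates, the words become values
  at $Z=b^M$ of algebraic functions $\tilde u_i(Z)$ of small height. The expansion lifts to a
  relation $f(\sum_i\tilde u_iG_i)\approx0$, where $G_i$ records the positions of the $i$-th word
  (Section~\ref{sec:curve}).
\item Differentiating gives a recurrence that would recover the position in the expansion from a
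  short window. Only $\exp(O(k\log k))$ windows can do so, and about $T$ are available
  (Section~\ref{sec:count}).
\end{itemize}

\subsection*{Earlier ideas used}
Lifting numerical relations to functional ones is the principle of Mahler's method; see
\cite{AF23}. Lemma~\ref{lem:runge} is a form of Runge's method, close to Habegger's proof of the
quasi-equivalence of heights \cite{Hab}. Lemma~\ref{lem:crit} eliminates variables through a
relation of Perron type, as in \cite{Jel05}, and Lemma~\ref{lem:gap} is a classical Wronskian
argument. Steps (ii) and (iii) of Lemma~\ref{lem:rank} adapt the rank bounds for design matrices of
Barak, Dvir, Wigderson and Yehudayoff \cite{BDWY} and of Dvir, Garg, Oliveira and Solymosi
\cite{DGOS}. We prove the versions that we need.

\section{Tools}

Write $\|P\|$ for the sum of the absolute values of the coefficients of $P$. We use the following
standard results; see \cite{BG06} for the first two.
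\begin{itemize}
\item \emph{Siegel's lemma.} A system of $v$ homogeneous linear equations in $u>v$ unknowns, with
  integer coefficients bounded by $H\ge1$, has a nonzero integer solution bounded by
  $(uH)^{v/(u-v)}$. By Bombieri and Vaaler \cite{BV83}, for any $u$ and $v$ the solution space has
  a basis of integer vectors whose maximum norms have product at most $(uH)^v$.
\item \emph{Factors.} If $Q$ divides $P\ne0$ in $\Z[Z,Y]$, then
  $\|Q\|\le2^{\deg_ZP+\deg_YP}\|P\|$.
\item \emph{Fine and Wilf} \cite{FW65}. A word of length at least $\ell+\ell'$ with periods $\ell$
  and $\ell'$ has period $\gcd(\ell,\ell')$.
\end{itemize}

In this section $M$ is an integer and $h$ a real number with
\begin{equation}\label{eq:M}
  n^{4/5}\le M\le n^{9/10},\qquad \sqrt n\le h\le M/T^{A-1}.
\end{equation}
Put $B=b^M$ and $m=\lceil n/M\rceil$, so that $T\le m\le h$. For a Laurent polynomial in $Z$ or a
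Puiseux series in $1/Z$, $\deg$ is the largest exponent of $Z$. For vectors, $\deg$ and $|\cdot|$
denote maxima over the entries.

\subsection{Small polynomials and special numbers}
A polynomial $P\in\Q[Z^{\pm1},Y_1,Y_2,\dots]$ is \emph{small} if
\begin{itemize}
\item its exponents of $Z$ are at most $T^{O(1)}m$ in absolute value;
\item its total degree in the $Y_i$ is at most $T^{O(1)}$;
\item $\|P\|$ and a common denominator of its coefficients are at most $\exp(T^{O(1)}h)$.
\end{itemize}
Each construction below enlarges the exponents in $T^{O(1)}$ in a way that does not depend on $A$,
and the constructions are nested to bounded depth. We take $A$ much larger than all exponents that
occur. Thus $\exp(T^{O(1)}h)\le B^\eps$ whenever $\eps\ge T^{-O(1)}$. The leading term dominates at
$Z=B$, so every nonzero small $P\in\Q[Z^{\pm1}]$ satisfies
\begin{equation}\label{eq:dom}
  P(B)\ne0,\qquad \bigl|\log_B|P(B)|-\deg P\bigr|\le T^{O(1)}h/M.
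\end{equation}
Determinants of size $T^{O(1)}$ with small entries are small. So are the factors in $\Z[Z,Y]$ of a
small polynomial, since $m\le h$.

A \emph{small function} is a germ at $Z=B$ of a root of a nonzero small polynomial in $\Z[Z,Y]$.
Its minimal polynomial is small. Applying \eqref{eq:dom} to the leading coefficient, the
discriminant and the constant term of that polynomial, we see that \emph{a small function is
holomorphic at $B$, and vanishes there only if it is zero}.

\begin{lemma}\label{lem:small}
\leavevmode
\begin{enumerate}
\item If $T^{O(1)}$ small functions $\varphi_i$ generate an extension of $\Q(Z)$ of degree
  $T^{O(1)}$, then $P(Z,\varphi_1,\varphi_2,\dots)$ is small for every small $P$. The reciprocal of
  a nonzero small function is small.
\item Let $y\in\Q$ and $P(B,y)=0$, with $P\ne0$ small. Exactly one small function $\tilde y$ has
  $\tilde y(B)=y$. Its minimal polynomial is irreducible over $\CC$.
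\item If $\varphi\ne0$ is small and $[\Q(Z,\varphi):\Q(Z)]\le\Delta$, then $\log_B|\varphi(B)|$ is
  within $T^{O(1)}h/M$ of a fraction with denominator at most $\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) After multiplication by a nonzero small element of $\Z[Z]$, each $\varphi_i$ is integral over
$\Z[Z]$, and all its branches are bounded on $\CC$ by $\exp(T^{O(1)}h)(1+|Z|)^{T^{O(1)}m}$. This
property passes to $P(Z,\varphi_1,\dots)$. Cauchy's estimates then bound the coefficients of its
characteristic polynomial. For reciprocals, reverse the minimal polynomial.

(2) Some irreducible factor of $P$ vanishes at $(B,y)$. Its discriminant does not vanish at $B$, so
$y$ is a simple root. This gives $\tilde y$. It also gives a smooth rational point, and hence
irreducibility over $\CC$. The difference of two choices of $\tilde y$ is small and vanishes
at~$B$.

(3) Let $\sum_iP_i(Z)Y^i$ be the minimal polynomial. The two largest terms $P_i(B)\varphi(B)^i$
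differ in absolute value by a factor at most $T^{O(1)}$. Apply \eqref{eq:dom}.
\end{proof}

A rational number $y$ as in (2) is called \emph{special}, and $\tilde y$ is its \emph{lift}.

\begin{lemma}\label{lem:crit}
Let $\Phi(Z,Y_1,\dots,Y_s)$ be small, of degree at most $d+1$ in $Y$, with $s=O(k)$. Every rational
critical value $y$ of $\Phi(B,\cdot)\colon\CC^s\to\CC$ is special, and
$[\Q(Z,\tilde y):\Q(Z)]\le\exp(O(k))$.
\end{lemma}

\begin{proof}
We may assume $\Phi\in\Z[Z,Y]$. Put $\delta=(d+1)^s$. There are finitely many critical values, so
the set $V$ of critical points with value $y$ is open and closed in the critical locus. Its
components have degree at most $\delta$, by B\'ezout's inequality. A coordinate $Y_i$ that is
nonconstant on a component omits at most $\delta$ values there, as one sees from the points at
infinity of a general curve section. We can therefore impose $Y_i=a$, with an integer
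$0\le a\le\delta$, and keep $V$ nonempty. After at most $s$ such steps we have a point $P$ with
$\Phi(B,P)=y$ that is an isolated zero, at $Z=B$, of at most $2s$ small polynomials $g_l$.

Choose successively $s$ combinations $F_i=\sum_la_i^{\,l}g_l$ with integers $1\le a_i\le2s\delta+1$.
We require that $F_i(B,\cdot)$ vanish identically on none of the at most $\delta$ components
through $P$ cut out by the earlier ones. Then $P$ is an isolated zero of $F(B,\cdot)$, where
$F=(F_1,\dots,F_s)$.

Let $J\le T^{O(1)}m$ be a positive integer bounding $\deg F_i$ and $\deg\Phi$, and let
$j=4(s+1)\delta$. We seek $Q(Z,U_1,\dots,U_s,Y_0)\ne0$, of degree less than $jJ$ in $Z$ and at most
$j$ in the other variables, with $Q(Z,F,\Phi)=0$. There are $jJ\binom{j+s+1}{s+1}$ unknowns and at
most $2jJ\delta\binom{j+s}{s}$ equations, which is at most half as many. Siegel's lemma gives a
small $Q$.

Let $Q_0$ be the lowest nonzero homogeneous part of $Q$ with respect to $U$. The map $F(B,\cdot)$
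is open at its isolated zero $P$. So for every $U\in\CC^s$ there are points $P_\eps\to P$ with
$F(B,P_\eps)=\eps U$ as $\eps\to0$. It follows that $Q_0(B,U,y)=0$ for all $U$. Any nonzero
coefficient of $Q_0$, viewed as a polynomial in $U$, is thus a small polynomial vanishing at
$(B,y)$, of degree at most $j$ in $Y_0$.
\end{proof}

\subsection{Runge's method}

\begin{lemma}\label{lem:runge}
Let $r\in\{1,2\}$, let $J\le T^{O(1)}m$ be a positive integer, and let $y\in\Z^r$ with
$|y|\le B^J$. Give $Z$ weight $1$ and each $Y_i$ weight $J$. Let $P\in\Z[Z,Y_1,\dots,Y_r]$ be
small, of degree $\Delta\ge1$ in $Y$ and of weighted degree $W\ge r\Delta J+m/T$. Then some small
$P^+\in\Z[Z,Y]$, not divisible by $P$, vanishes at $(B,y)$.
\end{lemma}

\begin{proof}
Put $j=\lceil2r\Delta WT/m\rceil\le T^{O(1)}$. Let $Q$ be an unknown combination of the monomials
$Z^aY^i$ of total degree $|i|\le j-\Delta$ in $Y$ with $-W-|i|J\le a<0$. We require that $PQ$
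contain no monomial with $-|i|J\le a<0$. There are at most $jJ\binom{j+r}r$ equations. The unknowns
outnumber them by
\[
  W\binom{j-\Delta+r}{r}-J\!\!\sum_{j-\Delta<|i|\le j}\!\!|i|
  \ \ge\ \binom{j+r}{r}\Bigl(W-\frac{r\Delta W}{j}-r\Delta J\Bigr)
  \ \ge\ \binom{j+r}{r}\frac m{2T}.
\]
So there is a small solution $Q\ne0$ with integer coefficients. Write $PQ=P^++P^-$, where
$P^+\in\Z[Z,Y]$ and $P^-$ has negative weighted degree. The integer $P^+(B,y)$ differs from
$P(B,y)Q(B,y)$ by at most $\|P^-\|/B<1$. Thus $P^+(B,y)=0$ provided that $P(B,y)=0$.
\emph{We add the condition $P(B,y)=0$ to the hypotheses of the lemma}; it holds in both
applications.

If $P^+=PQ_1$ with a polynomial $Q_1$, then $Q-Q_1=P^-/P$ has weighted degree less than $-W$. But
the monomials of $Q$ have weight at least $-W$, and none of them occurs in $Q_1$.
\end{proof}

\begin{lemma}\label{lem:integer}
\leavevmode
\begin{enumerate}
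\item Let $y$ be a special integer with $|y|\le B^J$, where $J$ is as above. There is a nonzero
  $q\in\Z[Z]$ with $\deg q\le m/T$ such that $q\tilde y$ is integral over $\Q[Z]$ and all its
  Puiseux expansions at infinity have degree at most $J+m/T$.
\item Let $\phi$ be special, and let $z$ be an integer with $|\phi-z|\le B^{-m/2}$. Then $z$ is
  special and $\tilde z\in\Q(Z,\tilde\phi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $P=\sum_{i\le\Delta}P_iY^i$ be the minimal polynomial of $\tilde y$, so that $P(B,y)=0$. A
small polynomial vanishing at $(B,y)$ vanishes at $(Z,\tilde y)$, and hence is divisible by $P$. By
Lemma~\ref{lem:runge}, $\deg P_i<(\Delta-i)J+m/T$ for all $i$. Take $q=P_\Delta$.

(2) Choose $J\le T^{O(1)}m$ so that $|z|\le B^J$ and the leading coefficient of the minimal
polynomial of $\tilde\phi$ has degree at most $J$. Multiply that coefficient by a power of $Z$ to
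get $q$ with $\deg q=J+\lfloor m/3\rfloor$. The minimal polynomial $R(Z,V)$ of $q\tilde\phi$ is
monic over $\Z[Z]$, of some degree $\Delta$ in $V$. In particular $q(B)\phi\in\Z$. The integers
$y_1=q(B)(\phi-z)$ and $y_2=z$ are bounded by $B^J$.

The polynomial $R(Z,Y_1+qY_2)$ vanishes at $(B,y_1,y_2)$. It contains $q^\Delta Y_2^\Delta$, so its
weighted degree is at least $2\Delta J+\lfloor m/3\rfloor$. Take $P^+$ from
Lemma~\ref{lem:runge}. The resultant in $V$ of $R(Z,V)$ and $P^+(Z,V-qY_2,Y_2)$ is small, nonzero,
and vanishes at $(B,z)$. Hence $y_1$ and $y_2$ are special, and
$\tilde y_1+q\tilde y_2=q\tilde\phi$.

Let $\tau$ be an automorphism of the algebraic closure that fixes $\Q(Z,\tilde\phi)$. Take $q_1,q_2$
from (1), and put $\psi_i=q_1q_2(\tau\tilde y_i-\tilde y_i)$. Both $\psi_i$ are integral, their
expansions have degree at most $J+2m/T<\deg q$, and $\psi_1=-q\psi_2$. So the norm of $\psi_2$ is a
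polynomial of negative degree. Therefore $\tau\tilde z=\tilde z$.
\end{proof}

\subsection{Lifting linear relations}

\begin{lemma}\label{lem:lift}
Let $H\in\Q[Z^{\pm1}]^r$ have small entries, with $r\le T$. Let $\gamma\in\Z^r$ satisfy
$|\gamma|\le B^J$ and $|\gamma\cdot H(B)|\le B^{-N}$, where $J$ is an integer and
$m\le J,N\le T^{O(1)}m$. There are small vectors $\mathbf s_l\in\Z[Z]^r$ with
\begin{equation}\label{eq:syz}
  \deg\mathbf s_l\le J+2m,\qquad\deg(\mathbf s_l\cdot H)\le2m-N,
\end{equation}
whose values $\mathbf s_l(B)$ are linearly independent and span a space containing $\gamma$.
Moreover:
\begin{enumerate}
\item every $\gamma'$ in that space has $|\gamma'\cdot H(B)|\le|\gamma'|B^{O(rJ)-N}$;
\item every combination $\gamma'$ of the $\mathbf s_l$ with Puiseux series as coefficients has
  $\deg(\gamma'\cdot H)\le\deg\gamma'+O(rJ)-N$.
\end{enumerate}
\end{lemma}

\begin{proof}
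For $0\le q<B^m$, expand the entries of $q\gamma$ in base $B$, giving the digits the sign of the
entry. This produces $r(J+m)$ digits in $(-B,B)$. Put $\eps=m/(2r(J+m))$. By the pigeonhole
principle, two values of $q$ have all corresponding digits within $4B^{1-\eps}$ of each other.
Subtracting gives $\Gamma\in\Z[Z]^r$ with $\deg\Gamma<J+m$, coefficients at most $4B^{1-\eps}$, and
$\Gamma(B)=q\gamma$ for some $0<q<B^m$. After clearing denominators, $\Gamma\cdot H$ has integer
coefficients smaller than $B/3$. Its leading term therefore dominates at $B$, and
$\deg(\Gamma\cdot H)\le m+1-N$.

The space of vectors satisfying \eqref{eq:syz} thus contains $Z^a\Gamma$ for $0\le a<m$. It is
defined by $T^{O(1)}m$ equations with integer coefficients at most $\exp(T^{O(1)}h)$. By
Bombieri--Vaaler, it has an integer basis whose logarithmic norms have sum at most $T^{O(1)}mh$.
Fewer than $m$ of these basis vectors fail to be small. Hence a nonzero polynomial multiple of
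$\Gamma$ lies in the span of the small ones.

Among the small ones choose a maximal family $\mathbf s_l$ that is independent over $\Q(Z)$. A
nonzero maximal minor of this family is small, so its value at $B$ is a nonzero integer. All
assertions now follow from Cramer's rule.
\end{proof}

\subsection{Gaps in algebraic series}

\begin{lemma}\label{lem:gap}
Let $\varphi$ be integral over $\CC[Z]$, with at most $\Delta$ conjugates. Suppose that these
conjugates, as Puiseux series in $1/Z$, have degree at most $J\ge1$. Let $g$ be a $\CC$-linear
combination of them, and let $\Pi\in Z^{-E}\CC[Z]$ with $E\ge0$. If $g\ne\Pi$, then
$\deg(g-\Pi)\ge-E-2\Delta^4J$.
\end{lemma}

\begin{proof}
Let $\delta$ be the discriminant of $\varphi$, so that $\deg\delta\le\Delta^2J$. The derivation
$\delta Z\,d/dZ$ preserves the integral closure $\mathcal O$ of $\CC[Z]$ in the splitting field. It
also preserves $Z^{-E}\mathcal O$, and it raises degrees by at most $\Delta^2J$. Choose conjugates
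$\varphi_1,\dots,\varphi_s$ forming a basis of the $\CC$-span of all conjugates. Let $W$ be the
Wronskian, for this derivation, of $\varphi_1,\dots,\varphi_s,\Pi$, where $\Pi$ is omitted if it
lies in that span.

Then $0\ne Z^EW\in\mathcal O$, and the conjugates of $W$ are constant multiples of $W$. Taking the
norm gives $\deg W\ge-E$. A constant change of basis makes $g-\Pi$ one of the functions in the
Wronskian, the others being conjugates of $\varphi$. Hence $\deg W\le\deg(g-\Pi)+2\Delta^4J$.
\end{proof}

\section{The word}\label{sec:word}

From now on we assume \eqref{eq:H}.

\subsection{Segments and runs}
The Rauzy graph has the blocks of length $n$ as vertices and those of length $n+1$ as edges. The
expansion is the walk $w_t=a_{t+1}\cdots a_{t+n}$, whose step from $w_t$ appends the digit
$a_{t+n+1}$. There are at most $kn$ vertices, and the edges outnumber them by at most $k$.

Mark $w_0$, every vertex of in-degree or out-degree at least two, and the successors of the
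vertices of out-degree at least two. After $O(k)$ further vertices are marked, the edges split into
$K=O(k)$ \emph{segments}. These are paths of lengths $n_1,\dots,n_K\le n$ that join marked vertices
and have no marked interior vertex.

Put $\ell_0=\lfloor n/(40dk)\rfloor$, and call a simple directed cycle \emph{short} if its length
is at most $\ell_0$. A closed walk of length $\ell\le\ell_0$ through $w$ shows that $w$ has period
$\ell$, and it appends the digits that continue this period. By Fine and Wilf the continuation does
not depend on $\ell$. So the short cycles are disjoint, and there are at most $k+1$ of them. Let
$D=\prod(b^\ell-1)$, with one factor for each short cycle, $\ell$ being its length. Then
$D^{2d}\le b^{n/10}$.

A \emph{run} is a maximal interval of times at which $w_t$ lies on a short cycle. Runs are finite
because $\xi$ is irrational. The last time of a run is its \emph{exit}. Suppose that $w_t$ and
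$w_{t'}$ lie on short cycles and $t<t'\le t+n/2$. Fine and Wilf, applied to their overlap, show
that the walk stays on one cycle from $t$ to $t'$. So a run follows a single cycle, and distinct
runs are more than $n/2$ apart. The first and last vertices of a run are marked.

A \emph{cut} is an endpoint of a run, or a time outside the runs at which $w_t$ is marked. Between
consecutive cuts the walk either follows a run or \emph{traverses} a segment. Outside the runs no
vertex recurs within $\ell_0$ steps. Hence an interval of length $n$ contains $O(k^2)$ cuts.

For $w$ on a short cycle, let $\rho(w)\in[0,1]$ be the number whose digits are $w$ followed by its
periodic continuation. Put $\rho(w)=0$ for the other vertices, and
\[
  X_t=b^{-t}\bigl(\lfloor b^t\xi\rfloor+\rho(w_t)\bigr).
\]
Then $Db^tX_t\in\Z$ and $|\xi-X_t|\le b^{-t}$. On a run, $X_t$ is constant and
$|\xi-X_t|\le b^{-t-n}$. A traversal of segment $i$ that ends at time $t$ adds $x_ib^{-t}$ to $X$.
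Here $x_i$ depends only on $i$, and
\[
  Dx_i\in\Z,\qquad|x_i|\le2b^n.
\]
We put $x_0=X_0$, and regard time $0$ as the end of a traversal of an empty segment with index~$0$.

\begin{lemma}\label{lem:exit}
There is a set $\cA_0$ of $O(k)$ integers in $[0,n]$ with the following property. For every exit
$s$, the number $-\log_b|\xi-X_s|-s$ lies in $[n,2n]$ and is within $O(1)$ of a sum of $O(k)$
elements of $\cA_0$.
\end{lemma}

\begin{proof}
The expansion of $\xi$ and the ultimately periodic expansion of $X_s$ first differ in position
$s+n+1$. Call the two digits $a,a'$, and let $\theta,\theta'\in[0,1]$ be the tails after them.
Suppose $a>a'$; the other case follows by exchanging the roles of the digits $0$ and $b-1$. Then
\[
  b^{s+n+1}(\xi-X_s)=\gamma+\theta,\qquad\gamma=(a-a'-1)+(1-\theta').
\]
The number $\gamma$ depends only on the edge by which the walk leaves the cycle, so it takes $O(k)$
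values. Also $b^{-\ell_0}\le\gamma\le b$, since the period contains the digit $a'\ne b-1$. This
settles the case $\theta\le\gamma$.

If $\theta>\gamma$, then $-\log_b\theta$ is within $1$ of the number $j\le\ell_0$ of consecutive
zeros appended from the cut $s+1$ on. Now $j$ is the total length of $O(k)$ segments, plus the
number of initial zeros appended along one more segment. Each of these quantities takes $O(k)$
values.
\end{proof}

We add to $\cA_0$ the $n_i$, the lengths of the short cycles, and $\lfloor n/10\rfloor$.

\subsection{Pieces}
A \emph{piece} is a sequence of segments, of total length at most $n$, that the walk traverses
consecutively with no run in between.

\begin{lemma}\label{lem:pieces}
There are $O(k^5)$ distinct pieces. The traversals can be grouped into pieces so that $O(1)$ of
them start in any interval of length $n$.
\end{lemma}

\begin{proof}
Only $O(k^4)$ pieces start before time $n$. For each other piece fix an occurrence, starting at
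$t\ge n$. For $1\le j<n$ take the block of $3n$ digits after position $t-j$. This block determines
the walk from $t-j$ to $t-j+2n$, and so the cuts strictly between these times. Two of those cuts
determine the piece and $j$. Each block therefore arises $O(k^4)$ times, and $p(3n)\le kn$ gives
the first claim. For the second, group greedily between consecutive runs.
\end{proof}

\section{The lengths}\label{sec:lengths}

Choose $f^*\in\Q[X]$ of degree less than $d$ with $f^*f'\equiv1\pmod f$. The Newton map
$\cN(X)=X-f(X)f^*(X)$ has degree less than $2d$, and $\cN(x)-\xi=O(|x-\xi|^2)$ near $\xi$. Let
$\nu$ be a common denominator of its coefficients.

For a finite set $\cA\supseteq\cA_0$, let $\cS$ consist of $\pm\cA$ and the integers of absolute
value at most $\sqrt n$. Write $R\cS$ for the set of sums of $R$ elements of $\cS$.

\subsection{Relations among exits}

\begin{lemma}\label{lem:relation}
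There is an integer $C_1=O(1)$ with the following property. Let $20n\le t\le T_0n$,
$\#\cA\le k^{3/2}$ and $k^3T_0\le R\le\exp(k^{1/4})$. Suppose that all cuts up to $t$ lie in
$R\cS$. Then any $C_1k$ exits in $(t,3t/2]$ have a nontrivial combination with coefficients
$0,\pm1$ that lies in $k^5R\cS$.
\end{lemma}

\begin{proof}
(i) \emph{Prediction.} Let $X$ be the sum of the terms $x_ib^{-t'}$ over the traversals that end at
times $t'\le t$. Then $|X-\xi|\le b^{n-t}$. The vector $\mathbf c=(D,Dx_0,\dots,Dx_K)$ has integer
entries bounded by $b^{2n}$. For each of the given exits $s$, let $s'\in R\cS$ be the least
multiple of $\lfloor n/10\rfloor$ with $s'\ge s$, and put $\Lambda_s=\nu D^{2d}b^{s'}$. Then
\[
  \Lambda_sX_s\in\Z,\qquad\Lambda_s\cN(X)=\Lambda_s\xi+O(b^{-3n}).
\]
The number $\Lambda_s\cN(X)$ is a sum of $k^{O(1)}$ terms $\pm b^u\mathbf c^\alpha$, where
$\mathbf c^\alpha$ is a monomial of degree $2d$ and $u\in(2d+1)R\cS$. The terms with $u\ge0$ are
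integers. Those with $u<-(4d+4)n$ contribute $O(b^{-3n})$. Let $\phi_s(\mathbf c)$ be the sum of
the others. For some integer $y_s$,
\[
  \eps_s:=\phi_s(\mathbf c)-y_s=\Lambda_s(\xi-X_s)+O(b^{-3n}).
\]
By Lemma~\ref{lem:exit}, $0<|\eps_s|\le b^{-n/2}$ and
\begin{equation}\label{eq:eps}
  \log_b|\eps_s|-\log_b(\nu D^{2d})+s\ \text{ is within $O(1)$ of }2R\cS.
\end{equation}

(ii) \emph{A set of digit positions.} Let $\omega(j)$ be the largest number of elements of
$jk^2R\cS$ among $n$ consecutive integers. For $1\le j\le k^2+1$ we have
$\sqrt n\le\omega(j)\le\exp(O(k^{7/4}))\sqrt n$. So $\omega(j+1)\le2\omega(j)$ for some
$j\le k^2$. Translate a set attaining $\omega(j)$ to a set $U\subseteq[0,n)$.

(iii) \emph{Pigeonhole.} Let $I$ run over the $k$-element subsets of the given exits, and consider
\[
  \Sigma=\sum_Iq_I\prod_{s\in I}\bigl(\phi_s(\mathbf c)-y_s\bigr).
\]
At first, let the $q_I$ be nonnegative integers whose nonzero base-$b$ digits occupy positions in
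$U$. There are $b^{\#U\binom{C_1k}{k}}$ choices.

Expand $\Sigma$ formally in $\mathbf c$ and the $y_s$. Each coefficient is a sum of fewer than
$b^{\sqrt n-1}$ terms $\pm b^u$, with $u\in U+k(2d+1)R\cS$ and $u=O(kn)$. Add the positive and the
negative terms separately. Carries move at most $\sqrt n$ places. So both sums have their nonzero
digits in a fixed set of $O(k\,\omega(j+1))=O(k\#U)$ positions. Each coefficient therefore takes at
most $b^{O(k\#U)}$ values.

Put $\kappa=1/(16d+16)$. The number of monomials of degree at most $(1-\kappa)k$ in the $y_s$ is at
most
\[
  \exp(O(k))\,(C_1-1)^{-\kappa k}\binom{C_1k}{k},
\]
where the implied constant does not depend on $C_1$. For large $C_1$, two choices of $(q_I)$ give
the same coefficients for all these monomials. Take their difference, and call it $(q_I)$ again.

(iv) \emph{Conclusion.} Each surviving term of $\Sigma$ involves fewer than $\kappa k$ factors
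$\phi_s$. Hence $b^{\lceil kn/4\rceil}\Sigma\in\Z$. Since $|\Sigma|\le2^{C_1k}b^{n-kn/2}$, we get
$\Sigma=0$. So two nonzero terms $q_I\prod_{s\in I}\eps_s$, belonging to sets $I\ne I'$, differ in
absolute value by a factor at most $2^{C_1k}$.

If $U$ contains neither $x$ nor $x+1$, then $q_I$ is within less than $b^x$ of a multiple of
$b^{x+2}$, and so $|q_I|\notin[b^x,b^{x+1})$. Thus $\log_b|q_I|$ is within $1$ of $U$ whenever
$q_I\ne0$. Together with \eqref{eq:eps} and $U-U\subseteq2k^4R\cS$, this gives
$\sum_{s\in I}s-\sum_{s\in I'}s\in k^5R\cS$.
\end{proof}

\begin{proposition}\label{prop:rank}
There is a set $\cA$ of $O(k\log k)$ integers, with $\cA_0\subseteq\cA\subseteq[0,2T_0n]$, such
that all cuts up to $T_0n$ lie in $T\cS$.
\end{proposition}

\begin{proof}
A cut $t\le2T_0n$ is obtained from $0$, or from an exit not later than $t$, by adding $O(k^2T_0)$
of the $n_i$. Start with $t=20n$ and $R=k^3T_0$, and let $\cA$ consist of $\cA_0$ and the $O(1)$
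exits up to $t$.

Take a maximal set of exits in $(t,3t/2]$ having no nontrivial combination with coefficients
$0,\pm1$ in $k^5R\cS$. By Lemma~\ref{lem:relation} it has fewer than $C_1k$ elements. Adjoin it to
$\cA$. By maximality, all cuts up to $3t/2$ now lie in $k^6R\cS$. Repeat with $3t/2$ and $k^6R$.
After $O(\log k)$ steps we pass $T_0n$, with $R=k^{O(\log k)}\le T$.
\end{proof}

\subsection{The new base}
We have $A\,\#\cA\,\log T=O(AC_0k^2\log^2k)$. So for small $c_0$,
\begin{equation}\label{eq:budget}
  T^{A\,\#\cA}\le n^{1/20}.
\end{equation}
By Dirichlet's theorem there is an integer $1\le q\le n^{1/20}$ such that $qa/n^{9/10}$ is within
$T^{-A}$ of an integer for every $a\in\cA$. Put
\[
  M=\lfloor n^{9/10}/q\rfloor,\qquad h=M/T^A.
\]
Then \eqref{eq:M} holds. Call an integer $t$ \emph{aligned} if it is within $T^{O(1)}h$ of a
multiple $E(t)M$ of $M$. The elements of $\cA_0$ and the cuts up to $T_0n$ are aligned.

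If $t$ is aligned and $|t|\le T^{O(1)}n$, then $b^{-t}$ is the value at $B=b^M$ of the small
monomial $\lambda(t)Z^{-E(t)}$, where $\lambda(t)=b^{E(t)M-t}$. On aligned integers $E$ is additive
and $\lambda$ is multiplicative. In particular, $D$ is the value at $B$ of a small polynomial of
degree at most $m$.

\section{The curve}\label{sec:curve}

Suppose that all cuts up to $\tau n$ are aligned. Define the small vector
$G^{(\tau)}=(G_0,\dots,G_K)$ by
\[
  G_i=\sum\lambda(t)Z^{-E(t)},
\]
summed over the traversals of segment $i$ that end at times $t\le\tau n$. With
$x=(x_0,\dots,x_K)$ we have $|x\cdot G^{(\tau)}(B)-\xi|\le b^{-(\tau-1)n}$.

\subsection{A special approximation}

\begin{proposition}\label{prop:field}
Suppose that \eqref{eq:M} holds and that the cuts up to $T_0n$ are aligned. There are special
numbers $y$ and $\xi^*$ such that $F=\Q(Z,\tilde y)$ has degree $\Delta\le\exp(O(k))$ over $\Q(Z)$,
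the lift of $\xi^*$ lies in $F$, and $|\xi-\xi^*|\le b^{-2Tn}$.
\end{proposition}

\begin{proof}
Write $G=G^{(T_0)}$. Let $\mathbf m(Y)$ be the vector of the $r=O(k^d)$ monomials of degree at most
$d$ in $Y_0,\dots,Y_K$. Then $f(Y\cdot G)=\mathbf m(Y)\cdot H$ with a small vector $H$. Apply
Lemma~\ref{lem:lift} to $\gamma=D^d\mathbf m(x)$, with $J=2dm$ and $N=T_0m/2$. Let $\Phi_j(Z,Y)$ be
the minors expressing that $\mathbf m(Y)$ lies in the span of the $\mathbf s_l$. They are small, of
degree $O(rm)$ in $Z$ and at most $d$ in $Y$, and they vanish at $(B,x)$.

Consider the common kernel of the gradients $\nabla_Y\Phi_j(B,x)$. By Cramer's rule it has a basis
of integer vectors $v$ with $|v|\le B^{O(krm)}$. The derivative of $\mathbf m$ at $x$ in the
direction $v$ lies in the span of the $\mathbf s_l(B)$. So Lemma~\ref{lem:lift}(1) gives
\[
  \bigl|f'(x\cdot G(B))\;v\cdot G(B)\bigr|\le B^{O(krm)-N}.
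\]
Since $f'(\xi)\ne0$ and $k^2rm=o(N)$, we get $|v\cdot G(B)|\le B^{-N/2}$.

Now apply Lemma~\ref{lem:lift} to $G$ and each $v$, and select a maximal independent family among
all the resulting vectors. We obtain small vectors $\mathbf t_l$, of degree $O(krm)$, with
$\deg(\mathbf t_l\cdot G)\le-N/3$. By \eqref{eq:dom} and Cramer's rule, their values at $B$ span a
space containing the kernel. Let $\delta$ be a nonzero maximal minor of the $\mathbf t_l$, or $1$
if the family is empty. Cramer's rule gives a small vector $\mathbf e$ with
$\mathbf t_l\cdot\mathbf e=\delta\,\mathbf t_l\cdot G$ for all $l$ and $\deg\mathbf e\le-N/4$.

Put $\pi=\delta G-\mathbf e$. Then $\pi(B)$ is orthogonal to the kernel, so it is a combination of
at most $K+1$ of the gradients. With one new variable $V_j$ for each of these, $\pi(B)\cdot x$ is a
critical value at $Z=B$ of the Lagrangian
\[
  \pi\cdot Y-\sum_jV_j\Phi_j(Z,Y).
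\]
By Lemma~\ref{lem:crit}, $y=\pi(B)\cdot x/\delta(B)$ is special and $\Delta\le\exp(O(k))$. Moreover
$|y-\xi|\le b^{-n}$.

Finally, apply the Newton map $\lceil\log_2(4T)\rceil$ times to $y$, and call the result $\xi^*$.
This iterate of $\cN$ has degree and logarithmic height $T^{O(1)}$, so Lemma~\ref{lem:small}(1)
applies. The error is at most $(O(b^{-n}))^{4T}\le b^{-2Tn}$.
\end{proof}

Call a number \emph{$F$-special} if it is special with lift in $F$. Lemma~\ref{lem:integer}(2),
with $\phi=P(B)\xi^*$, gives the following for every small $P\in\Q[Z^{\pm1}]$ with
$|P(B)|\le b^{(T+1)n}$:
\begin{equation}\label{eq:near}
  z\in\Z,\quad|P(B)\xi-z|\le b^{-2n/3}\quad\Longrightarrow\quad z\text{ is $F$-special.}
\end{equation}
Taking $P(B)=DB^{\lceil t/M\rceil}$ and $z=P(B)X_t$, we see that \emph{$X_t$ is $F$-special for
every time $t\le Tn$ in a run}. This does not require $t$ to be aligned.

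\subsection{The later cuts}

\begin{proposition}\label{prop:later}
There is an integer $1\le q\le\Delta$ such that $\cA_0$ and all cuts up to $Tn$ are aligned with
respect to $\lfloor M/q\rfloor$.
\end{proposition}

\begin{proof}
For an exit $s\le Tn$ the number $\xi^*-X_s$ is $F$-special, and it is nonzero by
Lemma~\ref{lem:exit}. By Lemma~\ref{lem:small}(3), $\log_B|\xi^*-X_s|$ is within $T^{O(1)}h/M$ of a
reduced fraction with denominator at most $\Delta$. Let $q$ be the least common multiple of these
denominators.

Suppose $q>\Delta$. Then some family of at most $\Delta$ denominators has least common multiple
$q'\in(\Delta,\Delta^2]$. A suitable product of powers of the corresponding numbers $\xi^*-X_s$,
with exponents less than $q'$, is $F$-special. The base-$B$ logarithm of its absolute value is
within $T^{O(1)}h/M$ of $1/q'+\Z$. This contradicts Lemma~\ref{lem:small}(3), since $1/q'+\Z$ is at
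distance at least $\Delta^{-3}$ from the fractions with denominator at most $\Delta$.

So $q\le\Delta$. By Lemma~\ref{lem:exit}, every exit up to $Tn$ is within $T^{O(1)}h$ of
$(M/q)\Z$. The same holds for every cut up to $Tn$, since a cut differs from $0$ or from an exit by
$O(k^2T)$ of the $n_i$. Rounding $M/q$ adds an error $O(qTn/M)\le h$.
\end{proof}

We replace $M$ by $\lfloor M/q\rfloor$ and keep $h$. Condition \eqref{eq:M} still holds, and we
apply Proposition~\ref{prop:field} once more. From now on $B$, $m$, $F$ and $\Delta$ refer to the
new $M$, and $G=G^{(T)}$. Let $\sigma$ run over the $\Delta$ embeddings of $F$, over $\Q(Z)$, into
the field of complex Puiseux series in $1/Z$.

\subsection{The lifted expansion}

\begin{proposition}\label{prop:lifted}
There is a vector $u=(u_0,\dots,u_K)$ of $F$-special numbers, with $Du_i\in\Z$ and
$|u_i|\le b^{O(kn)}$, such that for every $\sigma$ there is a root $\xi_\sigma$ of $f$ with
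\begin{equation}\label{eq:lifted}
  \deg(\tilde u^\sigma\cdot G-\xi_\sigma)\le-Tm/2.
\end{equation}
There is also a nonzero $q_0\in\Q[Z]$ of degree $O(m)$ such that every $q_0\tilde u_i$ is integral
over $\Q[Z]$, with expansions of degree $O(km)$.
\end{proposition}

\begin{proof}
We define a number $\mu(w)$ for each vertex $w$ visited at a cut up to $Tn$. Put $\mu(w)=0$ if
$w=w_0$ or if $w$ lies on a short cycle. Otherwise the first visit to $w$ ends a traversal of some
segment $i$, starting at a vertex $w'$, and we put $\mu(w)=b^{n_i}\mu(w')+x_i$. The recursion has
depth $O(k)$, so $D\mu(w)\in\Z$ and $|\mu(w)|\le b^{O(kn)}$.

We claim that $z_t=b^tX_t-\mu(w_t)$ is $F$-special for every cut $t\le Tn$. This is known when $t$
lies in a run. Otherwise let $t'\le t$ be the first visit to $w_t$. Then
$z_t-z_{t'}=\lfloor b^t\xi\rfloor-\lfloor b^{t'}\xi\rfloor$ is within $b^{-n}$ of
$(b^t-b^{t'})\xi$, so it is $F$-special by \eqref{eq:near}. Also $z_{t'}=0$ if $t'=0$, and
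$z_{t'}=b^{n_i}z_{t'-n_i}$ otherwise. Unwinding the recursion writes $z_t$ as a sum of $O(k)$
numbers obtained directly from \eqref{eq:near}, each multiplied by an aligned power of $b$. This
proves the claim.

Put $u_0=x_0$. If segment $i$, from $w'$ to $w$, has a traversal ending at a time $t\le Tn$, put
\[
  u_i=x_i+b^{n_i}\mu(w')-\mu(w)=z_t-b^{n_i}z_{t-n_i}.
\]
Put $u_i=0$ for the other segments. The $u_i$ are $F$-special, and Lemma~\ref{lem:integer}(1),
applied to the $Du_i$, provides $q_0$. The number $b^{-t}z_t$ is the same at both ends of a run.
Hence $u\cdot G(B)$ telescopes, and $|u\cdot G(B)-\xi|\le b^{O(kn)-Tn}$.

Write $f(Y\cdot G)=\mathbf m(Y)\cdot H$ as before. Apply Lemma~\ref{lem:lift} to
$D^d\mathbf m(u)$, with $J=O(km)$ and $N=2Tm/3$. The minors expressing that $\mathbf m(\tilde u)$
lies in the span of the $\mathbf s_l$ are small functions that vanish at $B$. They are therefore
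zero. By Lemma~\ref{lem:lift}(2), $\deg f(\tilde u^\sigma\cdot G)\le-Tm/2$ for every $\sigma$. As
$f$ has simple roots, \eqref{eq:lifted} follows.
\end{proof}

\section{The count: proof of Proposition~\ref{prop:main}}\label{sec:count}

\subsection{Windows that determine their position}

\begin{lemma}\label{lem:unit}
Let $\ell_1,\dots,\ell_L\in\CC[X]$ have degree at most one, and let $N\ge3$. At most
$(O(L^2\log(LN)))^L$ integers $x\in[-N,N]$ are roots of some nonzero polynomial
$\sum_l\lambda_l\ell_l$ with all $\lambda_l\in b^{\Z}$.
\end{lemma}

\begin{proof}
We use induction on $L$, the case $L=1$ being clear. We may assume that no $\ell_l$ is zero.
Discard the at most $2L$ integers at distance less than $1$ from a root of some $\ell_l$. On the
remaining integers each $|\ell_l(x)|$ varies by a factor at most $2N+1$. In a vanishing sum
$\sum_l\lambda_l\ell_l(x)$, the two largest terms differ in absolute value by a factor at most $L$.
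For their indices $l,l'$, the ratio $\lambda_l/\lambda_{l'}$ therefore has $O(\log(LN))$ possible
values. Fix $l$, $l'$ and this ratio, and merge the two polynomials into one.
\end{proof}

\begin{lemma}\label{lem:rank}
Let $L\ge2$, $J\ge100L$ and $N\ge LJ$ be integers, and let $P_l,Q_l\colon\Z\to\CC$ for
$1\le l\le L$. Let $\cW\subseteq[0,N]$ be a set of integers at mutual distance at least $J/2$.
Suppose that for each $E\in\cW$ there are $\lambda_l\in b^\Z$ and integers $E_l$ with
$|E_l-E|\le LJ$ such that:
\begin{enumerate}
\item $\sum_l\lambda_l(P_l+E_lQ_l)(a-E_l)=0$ for $E\le a<E+2J$;
\item with $S(a)=\sum_l\lambda_lQ_l(a-E_l)$, the matrix $(S(E+a+a'))_{0\le a,a'<J}$ has rank at
  least $J/10$.
\end{enumerate}
Then $\#\cW\le(L\log N)^{O(L)}$.
\end{lemma}

\begin{proof}
We regard $\lambda_l$ and $E_l$ as functions on $\cW$, which we assume nonempty. It suffices to
bound a subset of $\cW$ of proportion $L^{-O(L)}$.

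(i) \emph{Reduction.} Put $\omega=\lfloor J/(100L)\rfloor$ and $\eta=1/(400L^4)$. Passing to a
subset, we may write $E-E_l=\gamma_l+o_l$ with $\gamma_l$ constant and $0\le o_l\le\omega$. After
translating the arguments of $P_l$ and $Q_l$ by $\gamma_l$, condition (1) reads
\begin{equation}\label{eq:window}
  \sum_l\lambda_l(P_l+E_lQ_l)(a+o_l)=0\qquad(0\le a<2J).
\end{equation}

We maintain a partition of $\{1,\dots,L\}$, initially into singletons, such that $o_l-o_{l'}$ is
constant on $\cW$ whenever $l,l'$ lie in one class. For a class $C$ put
$v_C=(\lambda_l,E_l\lambda_l)_{l\in C}$, and let $V_C$ be the complex span of the values of $v_C$
on $\cW$. We repeat two operations for as long as possible.
\begin{itemize}
\item If $l,l'$ lie in different classes and $o_l-o_{l'}$ takes one value on a proportion at least
  $\eta$ of $\cW$, restrict to that subset and merge the two classes.
\item If some $v_C$ lies in a proper subspace of $V_C$ on a proportion at least $\eta$ of $\cW$,
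  restrict to that subset.
\end{itemize}
The number $r=\sum_C\dim V_C\le2L$ never increases, and the second operation decreases it. So the
process stops after at most $3L$ steps. Choose a representative in each class $C$, and write
$o_C,E_C$ for its $o_l,E_l$. Let $\Av$ denote the average over the final $\cW$.

(ii) \emph{Scaling.} Put $v=(v_C)_C\in\bigoplus_CV_C$. We claim that there are Hermitian norms on
the $V_C$ such that, in the orthogonal sum, the unit vector $\hat v=v/\|v\|$ satisfies
\begin{equation}\label{eq:iso}
  \Av\,|\chi(\hat v_C)|^2\ge\frac{\|\chi\|^2}{4L}\qquad\text{for every $C$ and every }\chi\in V_C^*.
\end{equation}
Start with any Hermitian norms. Consider $\Psi(g)=\Av\log\|gv\|$ on the group of
$g=(g_C)\in\prod_C\mathrm{GL}(V_C)$ with $\prod_C|\det g_C|=1$. Since $\cW$ is finite, there is
$\eps>0$ such that, for every $g_C$, the values of $v_C$ with $\|g_Cv_C\|<\eps\|g_C\|$ do not span
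$V_C$. They occur on a proportion less than $\eta\le1/\dim V_C$ of $\cW$. Up to an additive
constant independent of $g$, it follows that
\[
  \Av\log\|g_Cv_C\|\ \ge\ (1-\eta)\log\|g_C\|-\eta\log\|g_C^{-1}\|\ \ge\
  \frac{\log|\det g_C|}{\dim V_C}.
\]
Averaging over $C$ with weights $(\dim V_C)/r$ shows that $\Psi$ is bounded below.

A smooth function that is bounded below on a complete Riemannian manifold has points of arbitrarily
small gradient. Take such a point $g$ for a right-invariant metric, and use $\|g\,\cdot\|$ as the
new norm. For a block-diagonal Hermitian $H$ of trace zero, the derivative of $\Psi$ along
$\exp(tH)g$ is $\Av\langle H\hat v,\hat v\rangle$. So the block-diagonal matrix with blocks
$\Av\,\hat v_C\hat v_C^*$, which has trace $1$, is as close to $\mathrm{Id}/r$ as we wish. This
proves \eqref{eq:iso}.

(iii) \emph{The rank bound.} Consider unknowns $\chi_C(a)\in V_C^*$, for $0\le a<J+\omega$, and the
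system
\begin{equation}\label{eq:system}
  \sum_C\chi_C(a+o_C)(\hat v_C)=0\qquad(0\le a<J,\ E\in\cW).
\end{equation}
We claim that its solution space has dimension less than $J/10$. The condition that $\chi_C(a)=0$
outside $\omega\le a<J$ has codimension at most $2\omega r\le J/25$. On the vectors satisfying this
condition, consider the Hermitian form
\[
  \Av\sum_{0\le a<J}\Bigl|\sum_C\chi_C(a+o_C)(\hat v_C)\Bigr|^2=\mathcal D+\mathcal R,
\]
where $\mathcal R$ collects the cross terms between different classes. By \eqref{eq:iso},
$\mathcal D\ge\mathrm{Id}/(4L)$.

The block of $\mathcal R$ in position $((C,a),(C',a'))$ has Hilbert--Schmidt norm at most the
proportion of $\cW$ on which $o_C-o_{C'}=a-a'$. These proportions are at most $\eta$, and their sum
over $a'$ is at most $1$. Hence $\|\mathcal R\|_{\mathrm{HS}}^2\le L^2J\eta$. If the form vanishes
on a space of dimension $j$, then $\mathcal R$ has at least $j$ eigenvalues that are at most
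$-1/(4L)$. So $j\le16L^4J\eta=J/25$, and the claim follows.

(iv) \emph{Conclusion.} Let $\chi_C(a)$ be the functional
\[
  (c_l,c'_l)_{l\in C}\longmapsto\sum_{l\in C}(c_lP_l+c'_lQ_l)(a+o_l-o_C).
\]
By \eqref{eq:window}, its translates by $0\le a'<J$ solve \eqref{eq:system}. They therefore span a
space of dimension less than $J/10$. Suppose that, for some $E$, the vector
$(0,\lambda_l)_{l\in C}$ lies in $V_C$ for every $C$. Then the columns of the matrix in (2) are the
images of these translates under a linear map, which contradicts (2).

The spaces $V_C$ are cut out by at most $2L$ linear forms in total. So for each $E$, one of these
forms, with coefficients $(\alpha_l,\beta_l)_{l\in C}$, satisfies
\[
  \sum_{l\in C}\lambda_l(\alpha_l+\beta_lE_l)=0,\qquad\sum_{l\in C}\lambda_l\beta_l\ne0.
\]
The differences $E_l-E_C$ are constant for $l\in C$. By Lemma~\ref{lem:unit} there are
$(L\log N)^{O(L)}$ possibilities for $E_C$. Finally $E_C$ determines $E$, because $\omega<J/2$.
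\end{proof}

\subsection{Traces}
Write $\operatorname{Tr}$ for the trace from $F$ to $\Q(Z)$, and put $\partial=Z\,d/dZ$.

\begin{proposition}\label{prop:rational}
If $\varphi$ is a product of fewer than $d$ of the $\tilde u_i$, with repetitions allowed, then
$\sum_\sigma\xi_\sigma\varphi^\sigma\in\CC(Z)$.
\end{proposition}

\begin{proof}
Multiplying by a power of $q_0$, we replace $\varphi$ by $q_0^2\psi$, where $\psi$ is a product of
fewer than $d$ of the $q_0\tilde u_i$. Put
\[
  g=\sum_\sigma\xi_\sigma\varphi^\sigma,\qquad
  \mathbf q=\bigl(\operatorname{Tr}(\varphi\,\tilde u_i)\bigr)_i,\qquad
  \mathbf p=\bigl(\operatorname{Tr}((\partial\varphi)\,\tilde u_i)\bigr)_i.
\]
If $\psi_1,\psi_2\in F$ are integral over $\Q[Z]$, then the rational function
$\operatorname{Tr}(\psi_1\partial\psi_2)$ has order greater than $-1$ at every finite point, and so
is a polynomial. Hence $\mathbf p$ and $\mathbf q$ are polynomial vectors, of degree $O(km)$. By
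\eqref{eq:lifted}, both $\mathbf q\cdot G-g$ and $\mathbf p\cdot G-\partial g$ have degree at most
$-Tm/3$. Therefore
\begin{equation}\label{eq:ode}
  \deg\bigl(\mathbf p\cdot G-\partial(\mathbf q\cdot G)\bigr)\le-Tm/3.
\end{equation}

Group the traversals into pieces as in Lemma~\ref{lem:pieces}. A piece $\pi$ that starts at time
$t$ contributes $\lambda(t)Z^{-E(t)}G_\pi$ to $G$, where $G_\pi$ depends only on $\pi$. Let
$P_\pi(a)$ and $Q_\pi(a)$ be the coefficients of $Z^{-a}$ in
$\mathbf p\cdot G_\pi-\partial(\mathbf q\cdot G_\pi)$ and in $\mathbf q\cdot G_\pi$. The piece then
contributes
\[
  \lambda(t)\bigl(P_\pi+E(t)Q_\pi\bigr)\bigl(a-E(t)\bigr)
\]
to the coefficient of $Z^{-a}$ in \eqref{eq:ode}.

Let $S(a)$ be the coefficient of $Z^{-a}$ in $\mathbf q\cdot G$, and put $J=2m$. Call an integer
$j\in[T/8,T/4]$ \emph{bad} if $(S(jm+a+a'))_{0\le a,a'<J}$ has rank at least $J/10$. The
coefficients with $jm\le a<jm+2J$ involve only the pieces with $E(t)=jm+O(km)$. There are at most
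$L=O(k)$ of these, and we pad the list with zero terms. By Lemma~\ref{lem:pieces} there are
$k^{O(k)}$ possible lists of pieces. For each list, Lemma~\ref{lem:rank} applies with $E=jm$ and
$N=Tm$. As $\log N\le k^3$, the number of bad $j$ is at most
\[
  \exp(O(k\log k))\le T^{1/4}
\]
when $C_0$ is large.

So there are more than $T^{1/2}$ consecutive values $j=j_0,j_0+1,\dots$ that are not bad. For each
of them, the first $\lfloor m/5\rfloor+1$ columns of the matrix are dependent. This gives a nonzero
$\delta_j\in\Q[Z]$, of degree at most $m/5$, such that the coefficient of $Z^{-a}$ in
$\delta_j\,\mathbf q\cdot G$ vanishes for $jm\le a<(j+2)m$.

Put $\delta=\delta_{j_0}$. The coefficients of $\delta\,\mathbf q\cdot G$ satisfy the linear
recurrence given by $\delta_j$ for $jm\le a<(j+\frac95)m$. If they vanish for
$jm\le a<(j+\frac12)m$, they therefore vanish for $jm\le a<(j+\frac32)m$. By induction they vanish
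for $j_0m\le a<(j_0+T^{1/2})m$. Hence some $\Pi\in Z^{-j_0m}\Q[Z]$ satisfies
\[
  \deg(\delta g-\Pi)\le-j_0m-T^{1/2}m.
\]
Apply Lemma~\ref{lem:gap} to $\delta\varphi$, whose expansions have degree $O(km)$. Since
$\Delta^4k\le\exp(O(k))=o(T^{1/2})$, we obtain $\delta g=\Pi$.
\end{proof}

\subsection{End of the proof}
Put $\xi_0=\Delta^{-1}\sum_\sigma\xi_\sigma$. By \eqref{eq:lifted}, this is the value at infinity
of $\Delta^{-1}\operatorname{Tr}(\tilde u\cdot G)\in\Q(Z)$. So $\xi_0\in\Q$.

By Lemma~\ref{lem:small}(2), the Galois group over $\CC(Z)$ of the normal closure permutes the
embeddings $\sigma$ transitively. Averaging the rational function of
Proposition~\ref{prop:rational} over this group shows that it equals
$\xi_0\operatorname{Tr}\varphi$. Thus $\sum_\sigma(\xi_\sigma-\xi_0)\varphi^\sigma=0$ for every
monomial $\varphi$ of degree less than $d$ in the $\tilde u_i$. By linearity over $\CC(Z)$,
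\[
  \sum_\sigma(\xi_\sigma-\xi_0)\,Q(\tilde u^\sigma\cdot G)=0
  \qquad\text{for every }Q\in\CC[X]\text{ of degree less than }d.
\]
Choose $Q$ with $Q(\zeta)=\overline{\zeta-\xi_0}$ at each of the $d$ roots $\zeta$ of $f$, and take
constant terms. By \eqref{eq:lifted},
\[
  \sum_\sigma|\xi_\sigma-\xi_0|^2=0.
\]
So $f$ has the rational root $\xi_0$, although it is irreducible of degree $d\ge2$. This proves
Proposition~\ref{prop:main}, and with it Theorem~\ref{thm:main}.\qed

\section{Remarks on the exponent}

\begin{remark}
The size of $k$ is limited by \eqref{eq:budget}. Dirichlet's theorem is applied to $O(k\log k)$
lengths, and each is needed to a precision $\exp(-O(k\log k))$. This forces
$k^2\log^2k\ll\log n$. Exponential precision is used twice: for the B\'ezout number in
Lemma~\ref{lem:crit}, and for the number of windows in Lemma~\ref{lem:rank}.
\end{remark}

\begin{remark}
If a precision polynomial in $k$ sufficed in both places, the same count would allow every
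exponent $\eta<1$ at all large lengths. We have not been able to prove this. A bound
$p(n)\ge n^{1+\eps}$ is well beyond the method. We also do not obtain bounds at every length for
the continued fractions and the steering word studied in \cite{Ste26a,Ste26b}.
\end{remark}

\end{document}
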